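\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title[The classification of toric gravitational instantons]{On the classification of simply connected toric gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
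Andersson, Dahl and Nilsson proved that a simply connected toric gravitational instanton with finitely many fixed points is a Belinski--Zakharov soliton. We determine which solitons are smooth. For any number of fixed points, and for ALE, ALF and AF ends, we give a necessary and sufficient condition on the intersection form and the end for an instanton to exist. Outside the Gibbons--Hawking families the instanton is unique up to scale. The proof identifies the solitons with the minima of convex functions on the symmetric space of majorants of a quadratic form. As an application, every lens space of order at least three is the boundary at infinity of infinitely many ALF instantons.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
A Ricci-flat four-manifold with a two-torus of isometries is described by a harmonic map from a half-plane to the hyperbolic plane. The boundary values of the map record which circle of the torus collapses along each interval of the boundary. Kunduri and Lucietti \cite{KL1,KL2} and Li and Sun \cite{LS1} solved this boundary value problem. The resulting metrics have conical singularities in general, and to classify the smooth ones one must decide when all cone angles can be made equal to $2\pi$. This is possible for the instanton of Chen and Teo \cite{CT} and for an infinite sequence of manifolds found in \cite{LS1}. Andersson, Dahl and Nilsson \cite{ADN1} proved a solitonic form of Geroch's conjecture: the metrics are solitons in the sense of Belinski and Zakharov \cite{BZ}, and are given by a closed formula in finitely many \emph{soliton data}. See \cite{DMT} for a twistor representation. Smoothness thus becomes a system of polynomial equations. Their theorem does not say when this system has a solution, nor whether the metric determines the data. We answer both questions.

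A \emph{gravitational instanton} is a complete, non-compact, oriented Ricci-flat four-manifold with quadratic curvature decay. It is \emph{toric} if it has an effective isometric action of $T^2$ with connected stabilisers. Suppose that it is simply connected and has $n\ge1$ fixed points, and orient the Lie algebra $\mathfrak t$ of $T^2$. The fixed points cut the boundary of the orbit space into $n+1$ rods, whose stabilisers have primitive generators $v_0,\dots,v_n$. With the signs chosen so that $\det(v_{j-1},v_j)=-1$,
\[
v_{j-1}+v_{j+1}=\kappa_jv_j,\qquad \kappa_j\in\Z .
\]
The \emph{chain} $\kappa=(\kappa_1,\dots,\kappa_{n-1})$ determines the manifold and the action \cite{OR}. The intersection form is the tridiagonal matrix $Q_\kappa$ with diagonal $\kappa$ and with $-1$ next to the diagonal.

The end is of type ALE, ALF or AF. In the last two cases the Killing fields of bounded length form a line in $\mathfrak t$. Let $x$ be the linear form that vanishes on this line and has $x(v_0)=1$. The numbers $x_j=x(v_j)$ satisfy
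\begin{equation}\label{eq:marking}
x_{j-1}+x_{j+1}=\kappa_jx_j,\qquad x_0=|x_n|=1 .
\end{equation}
We call any real solution of \eqref{eq:marking} a \emph{marking} of $\kappa$. If $\det Q_\kappa\ne0$ there are two markings. If $\det Q_\kappa=0$, which is the AF case, then $x_1$ is a free parameter and records the twist of the end.

A \emph{block} of $Q_\kappa$ is a principal submatrix $B$ with consecutive indices. If $B$ is invertible, a \emph{majorant} of $B$ is a positive definite matrix $Z$ with $ZB^{-1}Z=B$. Let $Z_{<j}$ and $Z_{>j}$ be the principal submatrices with the indices below and above $j$; an empty determinant is $1$. Put
\begin{equation}\label{eq:muintro}
\mu(B)=\min_Z\ \max_j\ \frac{\det Z_{<j}+\det Z_{>j}}{|\det B|},
\end{equation}
where $Z$ runs over the majorants and $j$ over the indices of $B$. Put $\mu(B)=\infty$ if $B$ is singular. The block is \emph{stable} if $\mu(B)>1$.

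\begin{mainthm}[Classification]\label{thm:A}
Let $(M,g)$ be a simply connected toric gravitational instanton. Then the action has a finite number $n\ge1$ of fixed points, $g$ is a gravitational soliton whose data are unique up to normalisation, and exactly one of the following holds.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item For one of the two orientations, $g$ is a Gibbons--Hawking metric with collinear centres.
\item The end is ALF or AF, $n\ge2$, $|x_j|<1$ for $0<j<n$, and every block of $Q_\kappa$ is stable.
\item The end is ALE, $n\ge3$, $\mu(Q_\kappa)=1$, and every other block of $Q_\kappa$ is stable.
\end{enumerate}
Conversely, every marked chain that satisfies the conditions in \textup{(b)}, and every chain that satisfies those in \textup{(c)}, belongs to such an instanton. This instanton is unique up to an equivariant homothety.
\end{mainthm}

The normalisation is defined in \S\ref{subsec:formula}. A more general form of the theorem, which allows arbitrary cone angles, is Theorem~\ref{thm:config}. The conditions are semi-algebraic, so they can be decided for any given chain \cite{Tarski}. In \S\ref{sec:stab} we give tests for stability that involve only integer determinants. They have the following consequences.

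\begin{mainthm}\label{thm:B}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item If $\det Q_\kappa=0$, the markings of $\kappa$ that belong to instantons form either the empty set or the whole open interval on which $|x_j|<1$ for $0<j<n$.
\item Every lens space of order $p\ge3$ is the boundary at infinity of simply connected toric ALF instantons with arbitrarily large second Betti number. This fails for $p\le2$.
\item An instanton as in Theorem~\ref{thm:A}\textup{(c)} whose group at infinity has order $p$ has at most $6000p^2$ fixed points. Up to homothety there are finitely many for each $p$.
\end{enumerate}
\end{mainthm}

The closest earlier work is that of Aksteiner \cite{Aks}. He showed that the logarithms of the cone angles are, up to sign, the gradient of a strictly convex function of the rod lengths, and deduced uniqueness for AF ends. He also gave an existence criterion that is conditional on hypotheses about colliding turning points, and computer-certified catalogues up to twelve fixed points (AF, at specified twists) and eight fixed points (ALF). Andersson, Dahl and Nilsson adapted his convexity argument and classified the instantons with four fixed points \cite{ADN2}. The inequality $|x_j|<1$ appears in \cite[Cor.~11.2]{ADN1}. The bound $|\kappa_j|\le1$ of Li and Sun \cite[Lemma~A.20]{LS2} is the stability of the blocks of size one. The main new points here are the invariant $\mu$ and the unconditional existence and non-existence statements. The uniqueness of the soliton data was left open in \cite[Rem.~9.12]{ADN1}.

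Theorem~\ref{thm:A} makes no assumption on the fixed points. Their finiteness has a short proof in the toric case; for the topology and the ends of general instantons see \cite{LZ,Oz}. Simple connectivity is needed, because of the examples with Kasner ends recalled in \cite[\S2.1]{ADN1}.

One question remains open. The conjecture of Bando, Kasue and Nakajima \cite{BKN} predicts that case (c) never occurs, and this is known when the group at infinity is conjugate into $\mathrm{SU}(2)$ \cite{ADN3}. By Theorem~\ref{thm:A}, the toric case of the conjecture is equivalent to the statement that no integer chain satisfies the conditions in (c). By Theorem~\ref{thm:B}(iii) this is a finite problem for each group. We do not settle it.

The proof has three parts. First, a marking extends $Q_\kappa$ to a non-degenerate form of rank $n$. On the symmetric space of its majorants we consider Gram determinants $\fm$ and $\Delta_1,\dots,\Delta_{n-1}$. They are logarithmically convex along geodesics, as in the theory of Kempf and Ness \cite{KN}. Second, the critical points of $\fm+\sum\ell_j\log\Delta_j$ are Jacobi matrices, and their spectral measures are the soliton data with the rod lengths $\ell_j$. The cone angles are $2\pi\Delta_j$. The minimum value of this function plays the role of Aksteiner's potential, with the opposite sign. Third, we minimise $\fm$ under the constraints $\Delta_j\le1$. The rod lengths appear as Lagrange multipliers, and a Ptolemy relation shows that a multiplier vanishes exactly when some block is unstable. No analysis of degenerating metrics is required.

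In \S\ref{sec:toric} we state the results of \cite{ADN1} that we use, and treat the fixed points. The three parts of the proof occupy \S\S\ref{sec:maj}--\ref{sec:exist}, and Theorem~\ref{thm:A} is deduced in \S\ref{sec:proof}. Stability is studied in \S\ref{sec:stab}, and \S\ref{sec:ex} contains the proof of Theorem~\ref{thm:B} and examples.

\section{Toric instantons and soliton data}\label{sec:toric}
This section reduces the classification to a question about sequences of vectors in the plane.

\subsection{The closed formula}\label{subsec:formula}
For a measure $\tilde\omega=\sum_k\tilde\omega_k\delta_{w_k}$ with complex weights, let $H_s(\tilde\omega)$ be the determinant of the moment matrix $(\int t^{i+l}d\tilde\omega)_{0\le i,l<s}$, with $H_0=1$ and $H_{-1}=0$. Heine's formula \cite{Szego} reads
\begin{equation}\label{eq:heine}
H_s(\tilde\omega)=\sum_{|I|=s}h_I(\tilde\omega),\qquad h_I(\tilde\omega)=\prod_{k\in I}\tilde\omega_k\prod_{k<l\in I}(w_k-w_l)^2 .
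\end{equation}
Let $H^{(\gamma)}_{r+1}$ be $H_{r+1}$ with $\gamma$ added to the moment of order $2r-1$.

\emph{Soliton data} $(\omega,r,\gamma)$ consist of a measure $\omega$ with positive weights $\omega_k$ at nodes $w_1<\dots<w_n$, a number $\gamma\ge0$, and an integer $r$. Here $0\le r\le n-1$ if $\gamma=0$, and $0\le r\le n$ if $\gamma>0$. Put $r_k=(\rho^2+(z-w_k)^2)^{1/2}$ and $\varpi_k=(w_k-z-i\rho)/r_k$. Let $\varpi\omega$, $\mathbf r\omega$ and $\omega/\mathbf r$ have the weights $\varpi_k\omega_k$, $r_k\omega_k$ and $\omega_k/r_k$. The metric of the data is
\begin{equation}\label{eq:closed}
g=\frac{|\mathcal Y\,d\psi^0-\mathcal X\,d\psi^1|^2}{F_1F_2}+F_1F_2\,(d\rho^2+dz^2),
\end{equation}
where
\begin{align*}
\mathcal X&=H_r(\varpi\omega),&\mathcal Y&=H^{(\gamma)}_{r+1}(\varpi\omega)-i\gamma\rho\,\mathcal X,\\
F_1&=H_r(\mathbf r\omega)+\gamma H_{r-1}(\mathbf r\omega),&F_2&=H_{r+1}(\omega/\mathbf r)+\gamma H_r(\omega/\mathbf r).
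\end{align*}
Let $\omega_{(j)}$ be $\omega$ with the signs of its first $j$ weights reversed, and put
\[
V_j=\bigl(H_r(\omega_{(j)}),\,H^{(\gamma)}_{r+1}(\omega_{(j)})\bigr),\qquad 0\le j\le n .
\]

\begin{theorem}[Andersson, Dahl and Nilsson]\label{thm:ADN}
\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item For all soliton data, \eqref{eq:closed} is a Ricci-flat metric on $\{\rho>0\}$ in Weyl coordinates, and $\operatorname{Im}(\mathcal X\overline{\mathcal Y})=\rho F_1F_2$. The generators with cone angle $2\pi$ on the $j$-th rod are $\pm V_j$, and $\det(V_{j-1},V_j)<0$. If $\gamma>0$, then $\partial/\partial\psi^1$ has bounded length. If $\gamma=0$, then
\[
\det(V_{k-1},V_k)=-2\omega_kU_k^2,\qquad U_k=\sum_{|I|=r}h_I(\omega)\prod_{l\in I}|w_k-w_l| .
\]
\item A simply connected toric gravitational instanton with a finite positive number of fixed points is a gravitational soliton. After rescaling it is given by \eqref{eq:closed} in a positively oriented basis of $\mathfrak t$, with the rod vectors $V_j$. Its end is ALE if $\gamma=0$, and ALF or AF if $\gamma>0$.
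\item Suppose that $V_{j-1}+V_{j+1}=\kappa_jV_j$ with integers $\kappa_j$. For the lattice generated by the $V_j$, the metric \eqref{eq:closed} extends smoothly across the axis. If $\gamma>0$, the result is a toric gravitational instanton with an ALF or AF end.
\end{enumerate}
\end{theorem}
In \cite{ADN1}, part (i) is contained in 5.3, 7.2, 7.3, 7.5, 7.7, 8.3 and 8.8, part (ii) is Theorem~10.1 with Remark~10.3, and part (iii) is contained in 2.7, 7.5 and 11.4. The manifold in (iii) is simply connected, since $V_0$ and $V_1$ generate the lattice.

We call the data \emph{essential} if $r$ has neither its smallest nor its largest allowed value. The instantons with inessential data are the Gibbons--Hawking metrics with collinear centres, with either orientation \cite[Lemma~3.11, Prop.~11.3]{ADN1}, \cite[Thm.~7.4]{LS1}.

Two sets of data agree \emph{up to normalisation} if they have the same $r$ and are related by
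\begin{equation}\label{eq:normalise}
w_k\mapsto\alpha w_k+\beta,\qquad \omega_k\mapsto c\,\omega_k,\qquad \gamma\mapsto c\,\alpha^{2r-1}\gamma\qquad(\alpha,c>0).
\end{equation}
Transform $(\rho,z)$ together with the nodes. By \eqref{eq:heine} and \cite[(5.22)]{ADN1}, the functions $\mathcal X,\mathcal Y,F_1,F_2$ are then multiplied by positive constants, except that the translation adds a real constant multiple of $\mathcal X$ to $\mathcal Y$. A linear change of $(\psi^0,\psi^1)$ therefore makes the two metrics proportional. It matches the rod vectors, since these are determined by the cone angles.

\begin{lemma}\label{lem:ALE}
If $\gamma=0$ in Theorem~\ref{thm:ADN}\textup{(iii)}, the result is a gravitational instanton with an ALE end.
\end{lemma}
\begin{proof}
Let $R=(\rho^2+z^2)^{1/2}$. By \eqref{eq:heine}, $RF_1F_2\to H_r(\omega)H_{r+1}(\omega)$ as $R\to\infty$. The distance from a fixed point is therefore comparable to $R^{1/2}$, and the metric is complete. The volume density is $\rho F_1F_2$, so the volume of $\{R\le R_0\}$ is comparable to $R_0^2$. A complete Ricci-flat four-manifold with Euclidean volume growth has finite curvature energy and is ALE \cite{CN,BKN}.
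\end{proof}

\subsection{The fixed points}
\begin{lemma}\label{lem:fixed}
The torus action on a simply connected toric gravitational instanton has finitely many fixed points, and at least one.
\end{lemma}
\begin{proof}
The orbit space is a non-compact simply connected surface, and $\pi_1(M)$ is the quotient of the lattice by the generators of the stabilisers. If there is no fixed point, the stabiliser is a fixed circle along each boundary component. So there are at least two boundary components, and each is a line. A compact arc joining two of them cuts the orbit space into two non-compact parts, so $M$ has at least two ends. By the splitting theorem \cite{CG}, $M=\R\times M'$ with $M'$ a compact Ricci-flat three-manifold. Then $M'$ is flat and $\pi_1(M)$ is infinite, a contradiction.

Let $o$ be a fixed point and $\mathfrak r$ the distance from $o$. At any fixed point $y$ the torus acts on $T_yM$ as a maximal torus of $\mathrm{SO}(4)$. It fixes only $0$, so the fixed points are isolated. Suppose that there are fixed points $y$ with $\mathfrak r(y)$ arbitrarily large. By the curvature decay, $\exp_y$ is non-singular on the ball of radius $c\,\mathfrak r(y)$, for a constant $c>0$. The preimage of $y$ in this ball is discrete and invariant under the connected torus, so it is $\{0\}$. By Klingenberg's lemma the injectivity radius at $y$ is at least $c\,\mathfrak r(y)/2$. Volume comparison now shows that $M$ has Euclidean volume growth, so $M$ is ALE \cite{CN,BKN}. Far out in an ALE end, all minimal geodesics to $o$ start in an almost radial inward direction. But at $y$ the set of these directions is invariant under the torus, which contains $-1$. This is a contradiction.
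\end{proof}

\subsection{Configurations}
\begin{definition}
A \emph{configuration} is a sequence $v_j=(x_j,y_j)\in\R^2$, $0\le j\le n$, with
\[
v_0=(1,0),\qquad |x_n|=1,\qquad d_j:=\det(v_{j-1},v_j)>0\quad(1\le j\le n).
\]
Two configurations are \emph{equivalent} if their second coordinates differ by a common positive factor and their first coordinates agree.
\end{definition}
A marked chain gives a configuration with $v_1=(x_1,1)$ and all $d_j=1$. Soliton data give a configuration, up to equivalence: apply to the $V_j$ a linear map of negative determinant that takes $V_0$ to $(1,0)$ and has the first component $V_j\mapsto H_r(\omega_{(j)})/H_r(\omega)$. By Theorem~\ref{thm:ADN} the two constructions agree for an ALF or AF instanton.

For $\gamma=0$ we have $V_n=(-1)^r(H_r(\omega),-H_{r+1}(\omega))$, so $x_ny_n>0$. A chain with $\det Q_\kappa\ne0$ has exactly one marking with this property, and we use that marking for ALE ends.

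\section{Majorants}\label{sec:maj}
In this section we attach a symmetric space to a configuration $v$, and study Gram determinants on it.

\subsection{The quadratic form}
Put $v_{-1}=(0,-1)$ and $d_0=1$, so that $\det(v_{-1},v_j)=x_j$. Let $E$ be a real vector space with the basis $S_0,\dots,S_{n-1}$. Define a symmetric form $Q$ on $E$ by
\[
Q(S_j,S_j)=\frac{\det(v_{j-1},v_{j+1})}{d_jd_{j+1}},\qquad Q(S_{j-1},S_j)=-\frac1{d_j},
\]
the other products being zero. For $-1\le a<b\le n$ let $E_{ab}=\spn\{S_j:a<j<b\}$. Write $E_j=E_{-1,j}$, which has dimension $j$, and $N=E_{0n}$. For a symmetric form $Z$ put
\[
\lambda_{ab}(Z)=d_{a+1}\cdots d_b\,\det Z|_{E_{ab}},
\]
the determinant being taken in the basis $(S_j)$. The relation
\begin{equation}\label{eq:rec}
v_{j+1}=d_{j+1}Q(S_j,S_j)\,v_j-(d_{j+1}/d_j)\,v_{j-1}
\end{equation}
is also the three-term recurrence for $\lambda_{aj}(Q)$. Hence $\lambda_{ab}(Q)=\det(v_a,v_b)$, and $Q$ is non-degenerate. We write $D_{ab}=|\det(v_a,v_b)|$.

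For $0\le a<b\le n$,
\begin{equation}\label{eq:Eab}
E_{ab}=\{\phi\in E_b\cap N:\ Q(\phi,E_a)=0\}.
\end{equation}
Indeed, $\phi\in N$ has no $S_0$-component, and orthogonality to $S_0,\dots,S_{a-1}$ removes the components along $S_1,\dots,S_a$ one after the other.

A \emph{majorant} of a non-degenerate form $Q$ is an inner product $Z$ for which the operator $J$ defined by $Q=Z(J\cdot,\cdot)$ is an involution. A subspace is \emph{invariant} if $J$ preserves it. The orthogonal complements of an invariant subspace for $Q$ and for $Z$ coincide, and $Z$ restricts to a majorant on it. Conversely, majorants on a non-degenerate subspace and on its complement add up to a majorant. The quotient $D_{ab}/\lambda_{ab}(Z)$ is the absolute determinant of the compression of the orthogonal operator $J$ to $E_{ab}$. Therefore
\begin{equation}\label{eq:lower}
\lambda_{ab}(Z)\ge D_{ab},\quad\text{with equality if and only if $E_{ab}$ is invariant.}
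\end{equation}

A \emph{block} is an interval $[a,b]\subset[0,n]$ with $b-a\ge2$. If $D_{ab}\ne0$, put
\[
\mu_{ab}=\inf_Z\ \max_{a<j<b}\ \frac{\lambda_{aj}(Z)+\lambda_{jb}(Z)}{D_{ab}},
\]
where $Z$ runs over the majorants of $Q|_{E_{ab}}$. Otherwise put $\mu_{ab}=\infty$. The block is \emph{stable} if $\mu_{ab}>1$. The number $\mu_{ab}$ depends only on $v_a,\dots,v_b$, up to linear maps of positive determinant. If all $d_j=1$, then $Q|_N=Q_\kappa$, and $\mu_{ab}$ is the number \eqref{eq:muintro}.

Let $\cM$ be the set of majorants of $Q$, and define on it
\[
\Delta_j=\lambda_{-1,j},\qquad \fm=\lambda_{0n}.
\]
By \eqref{eq:lower}, $\Delta_0=\Delta_n=1$. If $x_ny_n>0$, let $\cM_0\subset\cM$ consist of the majorants for which $N$ is invariant. They correspond bijectively to the majorants of $Q|_N$. Whenever we use $\cM_0$ we pass to the equivalent configuration with $y_n=x_n$, so that $\fm=1$ on $\cM_0$. The symbol $\cM_*$ stands for either $\cM$ or $\cM_0$.

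\subsection{The Ptolemy relation}
\begin{lemma}\label{lem:ptolemy}
Let $0\le a<j<b\le n$, and let $E_{ab}$ be invariant for $Z\in\cM$. Then
\begin{equation}\label{eq:ptolemy}
\Delta_j\,D_{ab}=\Delta_a\,\lambda_{jb}+\Delta_b\,\lambda_{aj}.
\end{equation}
\end{lemma}
\begin{proof}
We use the $Z$-norm on the exterior powers of $E$, and write $\Sigma_{ab}=S_{a+1}\wedge\dots\wedge S_{b-1}$. Decompose $S_a=\phi+\phi'$ with $\phi\in E_{ab}$ and $\phi'\perp E_{ab}$, and put $\Theta=\phi\wedge\Sigma_{aj}$. Since $E_a\perp E_{ab}$,
\begin{equation}\label{eq:pt1}
|\Sigma_{-1,j}|^2=|\Sigma_{-1,a}\wedge\phi'|^2\,|\Sigma_{aj}|^2+|\Sigma_{-1,a}|^2\,|\Theta|^2 .
\end{equation}
The same computation with $j=b$, where the last term vanishes, gives
\[
|\Sigma_{-1,a}\wedge\phi'|=|\Sigma_{-1,b}|/|\Sigma_{ab}| .
\]

The factors of $\Theta$ are $Q$-orthogonal to $E_{jb}$. So $J\Theta$ lies in the top exterior power of the $Z$-orthogonal complement of $E_{jb}$ in $E_{ab}$. The component of $\Sigma_{a,j+1}$ in this line has the norm $|\Sigma_{ab}|/|\Sigma_{jb}|$. The inner product of $J\Theta$ with $\Sigma_{a,j+1}$ is the determinant of the triangular matrix $(Q(S_{i-1},S_l))_{a<i,l\le j}$, which is $\pm(d_{a+1}\cdots d_j)^{-1}$. Hence
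\[
|\Theta|=(d_{a+1}\cdots d_j)^{-1}\,|\Sigma_{jb}|/|\Sigma_{ab}| .
\]
Insert both expressions into \eqref{eq:pt1}, multiply by $d_0\cdots d_j$, and use $\lambda_{ab}=D_{ab}$.
\end{proof}
In particular,
\begin{equation}\label{eq:mu0n}
\Delta_j=\frac{\lambda_{0j}+\lambda_{jn}}{D_{0n}}\quad\text{on }\cM_0,\qquad\text{so}\qquad \mu_{0n}=\inf_{\cM_0}\ \max_{0<j<n}\Delta_j .
\end{equation}

\subsection{Pairs}
A \emph{pair} $(J,q)$ consists of a symmetric orthogonal $n\times n$ matrix and a vector in $\R^n$. We identify pairs that differ by changes of sign of the coordinates. Define $u_j(J,q)=(\xi_j,\eta_j)$ by
\[
\det(J+s\,qq^T)_{\le j}=\xi_j+s\,\eta_j ,
\]
where the subscript denotes the leading $j\times j$ submatrix.

Given $Z\in\cM$, orthonormalise $S_0,\dots,S_{n-1}$ to get a basis $e_1,\dots,e_n$. Let $J$ be the matrix of $Q$ in this basis. Let $q$ represent the linear form that gives the coefficient of $S_0$, so that $N=q^\perp$. This is the \emph{pair of $Z$}.

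\begin{lemma}\label{lem:pair}
The pair of $Z$ satisfies $u_j(J,q)=v_j/\Delta_j(Z)$ and $|q|^2=\fm(Z)$. Conversely, if $u_j(J,q)$ is a positive multiple of $v_j$ for every $j$, then $(J,q)$ is the pair of some $Z\in\cM$.
\end{lemma}
\begin{proof}
Replacing $v_{-1}$ by $v_{-1}+sv_0$ replaces $Q$ by $Q+s\,q\otimes q$. So $\lambda_{-1,j}(Q+s\,q\otimes q)=x_j+sy_j$, and division by $\Delta_j(Z)$ gives the first formula. By Cramer's rule $|q|^2=\det Z|_N/\det Z=\fm(Z)$.

For the converse let $Q'$ be the form with the matrix $J$. We construct a basis $S_0,\dots,S_{n-1}$ of $\R^n$, adapted to the coordinate flag, such that $\langle q,S_i\rangle=\delta_{i0}$ and $Q'$ is tridiagonal with $Q'(S_{i-1},S_i)=-1/d_i$. Since $q_1^2=\eta_1>0$, we can put $S_0=e_1/q_1$.

Given $S_0,\dots,S_{j-1}$, choose $0\ne S_j\in\R^{j+1}$ with $\langle q,S_j\rangle=0$ and $Q'(S_j,\R^{j-1})=0$. These are $j$ linear conditions. The argument for \eqref{eq:Eab} shows that $S_j\notin\R^j$. If $Q'(S_{j-1},S_j)$ were zero, $u_{j+1}$ would be a multiple of $u_j$. So $S_j$ can be scaled as required.

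Define $v_j'=(x_j',y_j')$ by $\lambda_{-1,j}(Q'+s\,q\otimes q)=x_j'+sy_j'$. It is a positive multiple of $v_j$, and $v_0'=v_0$. The $v_j'$ satisfy \eqref{eq:rec} with $Q'$ in place of $Q$, so $\det(v_{j-1}',v_j')=d_j$. By induction $v_j'=v_j$, and hence $Q'=Q$. The Euclidean inner product is the required majorant.
\end{proof}
Since $u_n=\det J\cdot(1,q^TJq)$, the elements of $\cM_0$ are those whose pair has $Jq=q$, and then $|q|=1$.

\begin{corollary}\label{cor:closed}
Let $\fm$ and all $\Delta_j$ be bounded above along a sequence in $\cM_*$. Along a subsequence they converge to their values at a point of $\cM_*$. In particular, the infimum defining a finite $\mu_{ab}$ is attained.
\end{corollary}
\begin{proof}
A subsequence of the pairs converges. Then $v_j/\Delta_j$ converges, and the limit is a positive multiple of $v_j$. Lemma~\ref{lem:pair} applies to the limiting pair. For the last statement, regard $v_a,\dots,v_b$ as a configuration and use \eqref{eq:mu0n}.
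\end{proof}

\subsection{Convexity}
Let $Z\in\cM$ have the pair $(J,q)$. Every inner product on $E$ is $Z(e^A\cdot,\cdot)$ for a unique symmetric $A$, and it is a majorant exactly when $AJ=-JA$. If $Z\in\cM_0$, it lies in $\cM_0$ exactly when $A$ also preserves $N$. Since $Jq=q$, this means $Aq=0$. Any two points of $\cM_*$ are therefore joined by a unique \emph{geodesic} $Z_s=Z(e^{sA}\cdot,\cdot)$, which stays in $\cM_*$.

For $\ell_1,\dots,\ell_{n-1}\ge0$ put
\[
\cL_\ell=\fm+\sum_{j=1}^{n-1}\ell_j\log\Delta_j .
\]
Choose $w_k$ with $w_{j+1}-w_j=\ell_j$, and let $W=\diag(w_1,\dots,w_n)$. Let $\Pi_j$ be the orthogonal projection onto $E_j$, so that $\sum_j\ell_j\Pi_j=w_n-W$.

\begin{lemma}\label{lem:convex}
The functions $\fm$ and $\log\Delta_j$ are convex along geodesics, and
\begin{equation}\label{eq:grad}
\frac{d}{ds}\Big|_{s=0}\cL_\ell(Z_s)=-\tr\bigl(A(W+qq^T)\bigr).
\end{equation}
If all $\ell_j>0$, then $\cL_\ell$ is strictly convex along every non-constant geodesic.
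\end{lemma}
\begin{proof}
Let $U\subset E$ be a subspace, and expand its top exterior power in eigenvectors of $A$. This gives $\det Z_s|_U=\sum_Ic_Ie^{s\alpha_I}$ with $c_I\ge0$. The logarithm of this sum is convex. Its derivative at $0$ is $\tr(A\Pi_U)$, where $\Pi_U$ is the projection onto $U$, and it is affine only if $AU\subset U$. Since $\tr A=0$ and $\fm\,\Pi_N=\fm-qq^T$, we obtain \eqref{eq:grad}.

Let all $\ell_j>0$, and suppose that the analytic convex function $\cL_\ell(Z_s)$ is not strictly convex. Then all its terms are affine. So $A$ preserves every $E_j$, and $\fm$ is constant, which gives $AN\subset N$ and $\tr A|_N=0$. It follows that $A$ acts as zero on $E/N$, so $AS_0=0$. The operator $A$ is skew for $Q$. By \eqref{eq:Eab} it preserves $E_{j-1,j+1}=\R S_j$, say $AS_j=\alpha_jS_j$. Since $Q(S_{j-1},S_j)\ne0$, we have $\alpha_j=-\alpha_{j-1}$. Hence $A=0$.
\end{proof}

By convexity, a critical point of $\cL_\ell$ on $\cM_*$ is a minimum. Let $\Pi_\pm$ be the projections onto the eigenspaces of $J$, and put $P=\ker(J+1)$. By \eqref{eq:grad}, $Z$ is critical if and only if
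\begin{equation}\label{eq:crit}
\Pi_+(W+qq^T)\Pi_-=0\quad\text{on }\cM,\qquad\qquad WP\subset P+\R q\quad\text{on }\cM_0 .
\end{equation}

\begin{lemma}[vanishing multipliers]\label{lem:split}
Let $Z$ be a critical point of $\cL_\ell$ on $\cM_*$. Let $[a,b]$ be a block with $\ell_j=0$ for $a<j<b$. Suppose that $a=0$ or $\ell_a>0$, and that $b=n$ or $\ell_b>0$. Then $E_{ab}$ is invariant.
\end{lemma}
\begin{proof}
Let $\phi\in E_{ab}$. The matrix $A=\phi\phi^T-(J\phi)(J\phi)^T$ anticommutes with $J$, and $Aq=0$ if $Z\in\cM_0$. So \eqref{eq:grad} gives
\[
\sum_j\ell_j\bigl(|\Pi_j\phi|^2-|\Pi_jJ\phi|^2\bigr)+\langle q,J\phi\rangle^2=0 .
\]
For $j\le a$ we have $\Pi_jJ\phi=0$, by \eqref{eq:Eab}. For $j\ge b$ we have $|\Pi_j\phi|=|\phi|=|J\phi|$. Every term is therefore non-negative, and so every term vanishes. This gives $J\phi\in N$, $J\phi\in E_b$ and $\Pi_a\phi=0$. The last equation says that $Q(J\phi,E_a)=0$. By \eqref{eq:Eab}, $J\phi\in E_{ab}$.
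\end{proof}

\section{Solitons as critical points}\label{sec:sol}
This section shows that the solutions of \eqref{eq:crit} with positive multipliers are soliton data. It uses the classical correspondence between measures and Jacobi matrices \cite{Szego}.

\subsection{The pair of a soliton}
Let $(\omega,r,\gamma)$ be soliton data, essential if $\gamma>0$, and put $W=\diag(w_k)$. Let $\pi_0$ be the unit vector in the direction of $(\sqrt{\omega_k})_k$. Orthonormalise $\pi_0,W\pi_0,W^2\pi_0,\dots$ to get $\pi_0,\dots,\pi_{n-1}$. Then $\pi_i$ has the entries $\sqrt{\omega_k}\,p_i(w_k)$, where $p_i$ are the orthonormal polynomials of $\omega$. Put $P_s=\spn(\pi_0,\dots,\pi_{s-1})$, and let $J$ be $-1$ on $P_r$ and $+1$ on $P_r^\perp$. For $r\ge1$ the three-term recurrence gives
\begin{equation}\label{eq:jacobi}
\Pi_+W\Pi_-=h\,\pi_r\pi_{r-1}^T,\qquad h>0 .
\end{equation}
The \emph{pair of the data} is $(J,q)$, where $q=\pi_r$ if $\gamma=0$, and
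\begin{equation}\label{eq:q}
q=\sqrt{h/\tau}\,(\pi_r-\tau\pi_{r-1}),\qquad \tau=\gamma\sqrt{H_{r-1}(\omega)/H_{r+1}(\omega)},
\end{equation}
if $\gamma>0$. By \eqref{eq:jacobi} this pair satisfies the first equation in \eqref{eq:crit} if $\gamma>0$, and the second if $\gamma=0$. The transformations \eqref{eq:normalise} preserve $J$ and $\tau$. For $\gamma>0$ they multiply $q$ by $\sqrt\alpha$.

\begin{lemma}\label{lem:hankel}
The vectors $u_j(J,q)$ form the configuration of the data.
\end{lemma}
\begin{proof}
Rescaling $q$ multiplies all $\eta_j$ by a positive constant. So we may take $q=\pi_r-\tau\pi_{r-1}$, with $\tau=0$ if $\gamma=0$. Let $G_j$ be the matrix $(\langle\pi_i,(1-2\Pi_j)\pi_l\rangle)_{0\le i,l\le r}$. It is the Gram matrix of $p_0,\dots,p_r$ for the signed measure $\omega_{(j)}$. We have $J=1-2\sum_{i<r}\pi_i\pi_i^T$, and $p_i$ has the leading coefficient $c_i=(H_i(\omega)/H_{i+1}(\omega))^{1/2}$. Sylvester's identity $\det(1+AB)=\det(1+BA)$ gives
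\[
\xi_j=\det\bigl((G_j)_{il}\bigr)_{i,l<r}=H_r(\omega_{(j)})/H_r(\omega).
\]

Now write $(\pi_0,\dots,\pi_{r-1},q)=(\pi_0,\dots,\pi_r)\,C$, with $C$ unipotent. The same identity gives
\[
\xi_j-2\eta_j=\det(J-2qq^T)_{\le j}=\det\bigl(G_j+(CC^T)^{-1}-1\bigr).
\]
The matrix $(CC^T)^{-1}-1$ has the entry $\tau$ in the positions $(r-1,r)$ and $(r,r-1)$, the entry $\tau^2$ in the position $(r,r)$, and no other entries.

On the other hand, add $\gamma$ to the moment of order $2r-1$ of $\omega_{(j)}$. This adds $\gamma c_{r-1}c_r=\tau$ to the entries $(r-1,r)$ and $(r,r-1)$ of $G_j$, and a number independent of $j$ to the entry $(r,r)$. The cofactor of the entry $(r,r)$ is $\xi_j$. Hence
\[
-2\eta_j=H^{(\gamma)}_{r+1}(\omega_{(j)})/H_{r+1}(\omega)+c\,\xi_j ,
\]
with $c$ independent of $j$. So $u_j$ is the image of $V_j$ under a linear map of the required kind.
\end{proof}

\begin{lemma}\label{lem:diag}
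Let $1\le r\le s\le n-1$. A diagonal matrix that maps $P_r$ into $P_s$ is a polynomial in $W$ of degree at most $s-r$. Moreover, $\R\pi_0=\{\chi:W^i\chi\in P_r\text{ for }0\le i<r\}$.
\end{lemma}
\begin{proof}
A vector $f(W)\pi_0$ with $\deg f\le n-1$ lies in $P_s$ if and only if $\deg f<s$. Apply the diagonal matrix to $\pi_0$: it equals $f(W)$ with $e=\deg f<s$. If $e>s-r$, then $W^{s-e}\pi_0$ lies in $P_r$ and its image does not lie in $P_s$. Similarly, if $\chi=f(W)\pi_0$ with $1\le e=\deg f<r$, then $W^{r-e}\chi\notin P_r$.
\end{proof}

\subsection{The soliton of a critical point}
\begin{proposition}\label{prop:crit}
Let all $\ell_j>0$, and let $Z$ be a critical point of $\cL_\ell$ on $\cM_*$, with the pair $(J,q)$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item If $\cM_*=\cM_0$, then $(J,q)$ is the pair of soliton data with $\gamma=0$.
\item If $\cM_*=\cM$ and $J$ is not diagonal, then $(J,q)$ is the pair of essential data with $\gamma>0$.
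\end{enumerate}
In both cases the nodes are the $w_k$, and the configuration of the data is $(v_j/\Delta_j(Z))_j$.
\end{proposition}
\begin{proof}
We first note that
\begin{equation}\label{eq:noeigen}
\text{if $e_k$ is an eigenvector of $J$, then $q_k\ne0$.}
\end{equation}
Otherwise $e_k$ would lie in $E_k\cap N$ and be $Q$-orthogonal to $E_{k-1}$. By \eqref{eq:Eab} it would lie in $E_{k-1,k}=0$. If $P=0$ in case (i), then \eqref{eq:noeigen} shows that $r=0$ and $\omega_k=q_k^2$ are the required data. So let $r=\dim P\ge1$.

By \eqref{eq:crit}, $\Pi_+W\Pi_-=\phi\psi^T$ with $\phi=\Pi_+q$ and $\psi\in P$. In case (ii), $\psi=-\Pi_-q$. We claim that $\phi$ and $\psi$ are non-zero, and that neither $P$ nor $P^\perp$ contains a coordinate vector. Recall that $W$ has distinct eigenvalues.
\begin{itemize}[leftmargin=*]
\item In case (i), $\phi=q\ne0$. Since $P\perp q$, \eqref{eq:noeigen} shows that $P$ contains no $e_k$. So $P$ is not $W$-invariant, and $\psi\ne0$.
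\item In case (ii), $J$ does not commute with $W$, so $\phi,\psi\ne0$. If $e_k\in P$, then $\psi_k\phi=\Pi_+We_k=0$. This gives $q_k=-\psi_k=0$, contrary to \eqref{eq:noeigen}.
\item In both cases, $e_k\in P^\perp$ would give $\phi_k\psi=\Pi_-We_k=0$, and hence $q_k=\phi_k=0$.
\end{itemize}

Choose $0\ne\chi\in P$ with $\langle\psi,W^i\chi\rangle=0$ for $0\le i\le r-2$. Then $\chi,W\chi,\dots,W^{r-1}\chi$ lie in $P$. They are independent, since otherwise they would span a $W$-invariant subspace of $P$, which would contain some $e_k$. So they span $P$. No $\chi_k$ vanishes, since $e_k\notin P^\perp$. Change the signs of the coordinates so that all $\chi_k>0$, and put $\omega_k=\chi_k^2$. Then $P=P_r$.

Comparison with \eqref{eq:jacobi} gives $\Pi_+q=c\,\pi_r$. We may assume $c>0$, since $q$ and $-q$ are identified. In case (i) this means $q=\pi_r$. In case (ii) it gives $\Pi_-q=-(h/c)\pi_{r-1}$, which is \eqref{eq:q} with $\tau=h/c^2$; this determines $\gamma>0$. The last statement follows from Lemmas~\ref{lem:pair} and~\ref{lem:hankel}.
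\end{proof}

\section{Existence and uniqueness}\label{sec:exist}
We now determine the configurations of essential data. No integrality is assumed, so the result also gives the possible cone angles of the conical solitons.

\begin{theorem}\label{thm:config}
Let $v$ be a configuration.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item It is the configuration of essential data with $\gamma>0$ if and only if $n\ge2$, $|x_j|<1$ for $0<j<n$, and all blocks are stable.
\item It is the configuration of essential data with $\gamma=0$ if and only if $n\ge3$, $x_ny_n>0$, $\mu_{0n}=1$, and all other blocks are stable.
\end{enumerate}
In each case the data are unique up to normalisation.
\end{theorem}
\begin{proof}
Let $\cM_*=\cM$ in (a) and $\cM_*=\cM_0$ in (b). Suppose first that essential data with the configuration $v$ are given. After a normalisation their pair has $u_j(J,q)=v_j$, by Lemma~\ref{lem:hankel}. By Lemma~\ref{lem:pair} it is the pair of some $Z\in\cM_*$ with all $\Delta_j(Z)=1$. By \eqref{eq:crit} and Lemma~\ref{lem:convex},
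\begin{equation}\label{eq:uniqmin}
Z\text{ is the only minimum of $\cL_\ell$ on $\cM_*$, where }\ell_j=w_{j+1}-w_j>0 .
\end{equation}

\emph{Step 1: uniqueness.} Let a second set of data, with the matrix of nodes $W'$, give $Z'$ and $\ell'$. Then
\[
\fm(Z)=\cL_\ell(Z)\le\cL_\ell(Z')=\fm(Z'),
\]
and the reverse inequality holds by symmetry. So $Z'=Z$ by \eqref{eq:uniqmin}. The two pairs therefore agree, and so do the integers $r$.

In case (a), \eqref{eq:crit} shows that $W'-W$ preserves $P_r$. In case (b) it shows that $W'$ maps $P_r$ into $P_{r+1}$, and $r+1\le n-1$. By Lemma~\ref{lem:diag}, $W'=\alpha W+\beta$ in both cases, and $\alpha>0$ because the nodes increase. The same lemma shows that the weights are proportional. Finally $\tau=|\Pi_-q|/|\Pi_+q|$ is the same for both. So the data are related by \eqref{eq:normalise}.

\emph{Step 2: the elementary conditions are necessary.} In case (a), if $|x_j|=1$ with $0<j<n$, then $E_j$ is invariant by \eqref{eq:lower}. So $\Pi_j$ preserves $P_r$, contrary to Lemma~\ref{lem:diag}. Since $|x_j|\le\Delta_j=1$, we get $|x_j|<1$. In case (b), \eqref{eq:uniqmin} shows that $\sum\ell_j\log\Delta_j\ge0$ on $\cM_0$. With \eqref{eq:mu0n} this gives $\mu_{0n}=1$.

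\emph{Step 3: stability is necessary.} Let $[a,b]$ be a block, different from $[0,n]$ in case (b). We first show that $E_{ab}$ is not invariant for $Z$. Suppose that it is, and put $s=b-a$. Then $E_{ab}$ is $Z$-orthogonal to $E_a$, so its vectors are supported on the $s$ coordinates $a+1,\dots,b$. It is also the sum of its intersections with
\[
P\cap q^\perp=P_{r'}\qquad\text{and}\qquad P^\perp\cap q^\perp=P_{r+1}^\perp ,
\]
where $r'=r-1$ in case (a) and $r'=r$ in case (b). By polynomial interpolation, the vectors of these two spaces that are supported on $s$ given coordinates form subspaces of the dimensions $\max(0,s-n+r')$ and $\max(0,s-r-1)$. In both cases we have
\[
s\ge2,\qquad r'\le n-2,\qquad r\ge1,\qquad s+r'-r\le n-1 .
\]
So the sum of the two dimensions is at most $s-2$. But $\dim E_{ab}=s-1$.

Now suppose that $\mu_{ab}\le1$. Then $Q|_{E_{ab}}$ is non-degenerate. Let $\sigma$ be the isometry of $Q$ that is $-1$ on $E_{ab}$ and $+1$ on its complement. Each of the subspaces
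\begin{equation}\label{eq:outer}
N,\qquad E_j\quad(j\le a\text{ or }j\ge b)
\end{equation}
either contains $E_{ab}$ or is $Q$-orthogonal to it, so $\sigma$ preserves it. Hence $\sigma^*Z\in\cM_*$, and it has the same Gram determinants as $Z$ on these subspaces.

Let $Z'$ be the midpoint of the geodesic from $Z$ to $\sigma^*Z$. By convexity, its Gram determinants on the subspaces \eqref{eq:outer} are at most those of $Z$. Since $\sigma$ reverses the geodesic, it fixes $Z'$, and so $E_{ab}$ is invariant for $Z'$.

Replace $Z'|_{E_{ab}}$ by a majorant that realises $\mu_{ab}$, and keep $Z'$ on the complement. The result $Z''$ lies in $\cM_*$. All majorants on $E_{ab}$ have the same determinant, so $Z''$ has the same Gram determinants as $Z'$ on the subspaces \eqref{eq:outer}. For $a<j<b$, Lemma~\ref{lem:ptolemy} gives $\Delta_j(Z'')\le\mu_{ab}\le1$. Hence $\cL_\ell(Z'')\le\cL_\ell(Z)$, and $Z''=Z$ by \eqref{eq:uniqmin}. Thus $E_{ab}$ is invariant for $Z$, which we have excluded.

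\emph{Step 4: multipliers.} From now on assume that $v$ satisfies the stated conditions. We construct $Z\in\cM_*$ and $\ell_j\ge0$ such that
\begin{equation}\label{eq:KKT}
Z\text{ is critical for }\cL_\ell,\qquad \Delta_j(Z)\le1\text{ for all }j,\qquad \Delta_j(Z)=1\text{ if }\ell_j>0 .
\end{equation}

In case (a) there is a majorant with $\Delta_j<1$ for all $0<j<n$. To see this, note that $Q|_{E_j}$ is non-degenerate exactly when $x_j\ne0$, and that no two consecutive $x_j$ vanish. So $E$ is a $Q$-orthogonal sum of lines and planes, with one plane $E_{j+1}\cap E_{j-1}^\perp$ for each $j$ with $x_j=0$. Take a sum of majorants of these pieces. If $x_j\ne0$, then $\Delta_j=|x_j|<1$. If $x_j=0$, then $E_j$ meets the corresponding plane in a null line. A boost of the plane then makes $\Delta_j$ as small as we wish.

By Corollary~\ref{cor:closed}, $\fm$ has a minimum $Z$ on the set where all $\Delta_j\le1$. No geodesic through $Z$ decreases $\fm$ and all active constraints to first order. By the separation theorem there are $c\ge0$ and $\ell_j\ge0$, not all zero, such that $Z$ is critical for $c\,\fm+\sum\ell_j\log\Delta_j$, and $\ell_j=0$ for the inactive constraints. If $c=0$, then $\sum\ell_j\log\Delta_j$ has the minimum value $0$, by convexity. This contradicts the previous paragraph. So we may take $c=1$, and \eqref{eq:KKT} holds.

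In case (b) let $Z\in\cM_0$ minimise $\max_{0<j<n}\Delta_j$. The minimum is $\mu_{0n}=1$. The same separation argument gives \eqref{eq:KKT}, with the $\ell_j$ not all zero.

\emph{Step 5: the multipliers are positive.} Suppose that some $\ell_j$ vanishes, and let $(a,b)$ be a maximal interval of such indices. In case (b), $[a,b]\ne[0,n]$. By Lemma~\ref{lem:split}, $E_{ab}$ is invariant, so $D_{ab}\ne0$. We have $\Delta_a=\Delta_b=1$ by \eqref{eq:KKT}. Lemma~\ref{lem:ptolemy} then gives $\mu_{ab}\le\max_{a<j<b}\Delta_j\le1$, contrary to stability.

So all $\ell_j>0$ and all $\Delta_j=1$. In case (a), $J$ is not diagonal, since $|J_{11}|=|x_1|<1$. Proposition~\ref{prop:crit} now gives data with the configuration $v$, and they are essential in case (a). If in case (b) $r$ were $0$ or $n-1$, then $J|_N=\pm1$ and $E_{02}$ would be invariant. Lemma~\ref{lem:ptolemy} would give $\mu_{02}\le1$, which is excluded since $n\ge3$.
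\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:fixed} and Theorem~\ref{thm:ADN}(ii), the number of fixed points is finite and positive, and $g$ is a soliton. The integer $r$ is determined by the rod structure \cite[\S3.3]{ADN1}.

If the data are inessential, we are in case (a). By \eqref{eq:heine}, $F_1F_2$ is then a constant multiple of
\[
\gamma+\sum_k\frac{\omega_k}{r_k},\qquad \sum_k\frac{\omega_k^*}{r_k},\qquad\text{or}\qquad 1+\gamma\sum_k\frac{\omega_k^*}{r_k},
\]
according as $r=0$, $(r,\gamma)=(n-1,0)$, or $r=n$. Here $1/\omega_k^*=\omega_k\prod_{l\ne k}(w_k-w_l)^2$. So the conformal factor determines the data up to normalisation.

If the data are essential, Theorem~\ref{thm:config} gives (b) or (c), and the uniqueness of the data. The cases exclude each other. Indeed, in (a) either $n=1$ or all $\kappa_j=\pm2$, and the blocks $(\pm2)$ have $\mu=1$.

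Conversely, take a marked chain as in (b), or a chain as in (c) with the marking that has $x_ny_n>0$. Theorem~\ref{thm:config} gives data with this configuration. Their vectors $V_j$ satisfy $V_{j-1}+V_{j+1}=\kappa_jV_j$. By Theorem~\ref{thm:ADN}(iii) and Lemma~\ref{lem:ALE}, they define a simply connected toric gravitational instanton with the given chain and type of end, and in case (b) with the given marking.

Any two such instantons have the same data up to normalisation. By the discussion after \eqref{eq:normalise}, their principal parts are related by an equivariant homothety. It extends to the metric completions, which are the two instantons.
\end{proof}

\section{Stability of blocks}\label{sec:stab}
This section gives sufficient conditions for stability in terms of the determinants $D_{ab}$.

\subsection{The triangle inequality}
\begin{lemma}\label{lem:triangle}
A block $[a,b]$ is stable in each of the following cases.
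\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item $D_{ab}\le d_{a+1}$.
\item $D_{aj}+D_{jb}>D_{ab}$ for some $a<j<b$.
\item $D_{aj}+D_{jb}=D_{ab}$ for some $a<j<b$, $b-a\ge3$, and all smaller blocks contained in $[a,b]$ are stable.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $[a,b]=[0,n]$ and $x_ny_n>0$. Suppose that some $Z\in\cM_0$ has all $\Delta_j\le1$. By \eqref{eq:mu0n} and \eqref{eq:lower},
\[
D_{0n}\ge\lambda_{0j}+\lambda_{jn}\ge D_{0j}+D_{jn}.
\]
This excludes (ii). It excludes (i) as well, since $\lambda_{01}=d_1$ and $\lambda_{1n}>0$. In case (iii) equality holds, so $\Delta_j=1$ and both $E_{0j}$ and $E_{jn}$ are invariant. At least one of $[0,j]$ and $[j,n]$ is a block, and by Lemma~\ref{lem:ptolemy} it is not stable.
\end{proof}
So in a chain with $|\kappa_j|\le1$ the number $\mu_{ab}$ has to be computed only when $v_{a+1},\dots,v_{b-1}$ all lie in the open parallelogram with the vertices $\pm v_a,\pm v_b$. This is the parallelogram used for ALE ends in \cite{ADN2,ADN3}.

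\subsection{Long blocks}
A block inside its parallelogram is still stable if it is long enough.
\begin{proposition}\label{prop:long}
If all $d_j=1$ and $b-a>6000\,D_{ab}^2$, then $[a,b]$ is stable.
\end{proposition}
\begin{proof}
We may assume that $[a,b]=[0,n]$, $p=D_{0n}\ne0$ and $n\ge5$. Suppose that $\mu_{0n}\le1$; we show that $n\le6000p^2$.

\emph{A soliton with equally spaced nodes.} By \eqref{eq:mu0n} and \eqref{eq:lower}, the $\Delta_j$ have positive lower bounds on $\cM_0$. By Corollary~\ref{cor:closed}, $\sum_j\log\Delta_j$ attains its minimum there, and the minimum is at most $0$. Proposition~\ref{prop:crit} gives data with $\gamma=0$, the nodes $w_k=k$ and the configuration $(v_j/\Delta_j)_j$. Write $H_s=H_s(\omega)$. By Theorem~\ref{thm:ADN}(i),
\begin{equation}\label{eq:mk}
m_k:=\frac{\omega_kU_k^2}{H_rH_{r+1}}=\frac{|\det(V_{k-1},V_k)|}{|\det(V_0,V_n)|}=\frac1{p\,\Delta_{k-1}\Delta_k},\qquad\text{so}\qquad\frac1n\sum_k\log m_k\ge-\log p .
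\end{equation}

\emph{Bounds for the conformal factor.} The function $f=F_1F_2/(H_rH_{r+1})$ satisfies
\begin{equation}\label{eq:fbounds}
f\le\frac1\rho,\qquad f\ge\frac{m_k}{r_k}\quad\text{for every }k,\qquad f\ge\frac1{\max_kr_k}.
\end{equation}
The first bound follows from $\rho F_1F_2=\operatorname{Im}(\mathcal X\overline{\mathcal Y})$, since $|\mathcal X|\le H_r$ and $|\mathcal Y|\le H_{r+1}$ by \eqref{eq:heine}. For the second, keep in $F_2$ only the sets that contain $k$. With sums over the $r$-sets $I$ and $h_I=h_I(\omega)$, the Cauchy--Schwarz inequality gives
\[
F_1F_2\ge\frac{\omega_k}{r_k}\Bigl(\sum_Ih_I\prod_{l\in I}r_l\Bigr)\Bigl(\sum_Ih_I\prod_{l\in I}\frac{(w_k-w_l)^2}{r_l}\Bigr)\ge\frac{\omega_kU_k^2}{r_k}.
\]
The same inequality gives $F_1\,H_r(\omega/\mathbf r)\ge H_r^2$. For a positive measure, $H_{r+1}/H_r$ is the least squared norm of a monic polynomial of degree $r$. So $F_2/H_r(\omega/\mathbf r)\ge H_{r+1}/(H_r\max_kr_k)$, and the third bound follows.

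\emph{Superharmonicity.} Put $e^{2\nu}=F_1F_2$, and let $\Phi$ be the Gram matrix of the Killing fields divided by $\rho$, a map into the hyperbolic plane. The Ricci-flat equations \cite[\S2.1]{ADN1} are
\begin{gather*}
\nabla_\rho\Phi_\rho+\nabla_z\Phi_z=-\Phi_\rho/\rho,\\
\nu_\rho=-\frac1{4\rho}+\frac\rho4\bigl(|\Phi_\rho|^2-|\Phi_z|^2\bigr),\qquad \nu_z=\frac\rho2\langle\Phi_\rho,\Phi_z\rangle .
\end{gather*}
They imply $(\partial_\rho^2+\partial_z^2)(\nu+\frac14\log\rho)=-\frac14|d\Phi|^2$. So $\varphi=\log f+\frac12\log(n\rho)$ is superharmonic in the half-plane.

\emph{Averaging.} Consider the square $1\le\rho\le n+1$, $\frac12\le z\le n+\frac12$. Multiply the Laplacian of $\varphi$ by the distance to the boundary of the square, and integrate by parts. This shows that the mean of $\varphi$ over the perimeter is at most its mean over the diagonals.

Put $s=(\rho-1)/n$. On the square $r_k\le\frac32n$, since $n\ge5$. By \eqref{eq:fbounds},
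\[
\tfrac12\log s-\log\tfrac32\le\varphi\le-\tfrac12\log s .
\]
The mean over the diagonals is therefore at most $\frac12$. The mean over the side $s=1$ is at least $-\log\frac32$. The mean over each side $z=\mathrm{const}$ is at least $-\frac12-\log\frac32$. On the side $\rho=1$ we have $r_k^2\le\frac54$ for $|z-k|\le\frac12$. By \eqref{eq:fbounds} and \eqref{eq:mk}, the mean over this side is at least $\frac12\log n-\log p-\frac12\log\frac54$. Adding the four sides,
\[
\tfrac12\log n-\log p-\tfrac12\log\tfrac54-1-3\log\tfrac32\le2 .
\]
Hence $n\le\frac54(\frac32)^6e^6p^2<6000p^2$.
\end{proof}

\section{Consequences and examples}\label{sec:ex}
\subsection{Proof of Theorem~\ref{thm:B}}
(i) If $\det Q_\kappa=0$, the $x_j$ are affine functions of $x_1$, and $|x_n|=1$ holds automatically. The conditions $|x_j|<1$ define an open interval. Stability does not involve the marking, so Theorem~\ref{thm:A} gives the claim.

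(ii) The boundary at infinity is the lens space determined by the lattice and the two outer rod vectors \cite{OR}. For $L(p,p')$ these are $u=(1,0)$ and $u'=(p',p)$ in $\Z^2$. A linear form with $x(u)=1$ and $x(u')=\pm1$ has $x(0,1)=(\pm1-p')/p$.

If $p\le2$, this is an integer for both signs. The conditions in Theorem~\ref{thm:A}(b) then force $x_j=0$ for $0<j<n$, so $n=2$. The Gibbons--Hawking metrics have $n=p$. This proves the last statement.

Let $p\ge3$. For one choice of sign $x(\Z^2)=K^{-1}\Z$ with $K\ge2$. Choose a basis of the lattice in which $x(i,k)=k/K$. Regard the primitive vectors $\pm(i,k)$ as the vertices $i/k$ of the Farey triangulation, in which two vertices are adjacent when they form a basis of the lattice. Call a vertex \emph{small} if its denominator is less than $K$, that is, if $|x|<1$ there.

Each of $u$ and $u'$ has the denominator $K$ and is the mediant of two adjacent small vertices. By the Euclidean algorithm, every edge with small vertices is joined to the edge $\{0/1,1/0\}$ through triangles with small vertices. So there are edges $\mathsf e_1,\dots,\mathsf e_m$ with small vertices and the following properties. Consecutive edges are two sides of one triangle, $\mathsf e_1$ spans a triangle with $u$, and $\mathsf e_m$ spans a triangle with $u'$. Let $D$ be the largest absolute determinant of two of the vertices involved, and take any $L>6000D^2$.

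Define a walk as follows. Step from $u$ to a vertex of $\mathsf e_1$. Go back and forth along $\mathsf e_1$ for at least $L$ steps, and stop at the vertex shared with $\mathsf e_2$. Continue in the same way along $\mathsf e_2,\dots,\mathsf e_m$, and finally step to $u'$. Choose the signs of the vectors along the walk so that consecutive ones have determinant $1$. This gives a marked chain with $|x_j|<1$ for $0<j<n$.

A block with $b-a>L$ is stable by Proposition~\ref{prop:long}. A block with $b-a\le L$ uses at most two edges, which lie in one triangle. So it has $D_{ab}\le1$, and it is stable by Lemma~\ref{lem:triangle}(i). Theorem~\ref{thm:A} gives an instanton. Its end is ALF since $p\ne0$, and its second Betti number is $n-1>L$.

(iii) The order of the group at infinity is $p=|\det Q_\kappa|=D_{0n}$. Since $\mu_{0n}=1$, Proposition~\ref{prop:long} gives $n\le6000p^2$. The blocks of size one are stable, so $|\kappa_j|\le1$. This leaves finitely many chains, and each has at most one such instanton up to homothety. \qed

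\subsection{The ends of the AF families}
Aksteiner found that the AF chains of his catalogue are composed of simpler pieces, which appear at the ends of the interval of twists \cite{Aks}. A composition rule of this kind holds for every $n$.
\begin{corollary}
Let $\det Q_\kappa=0$ and $|\kappa_j|\le1$, and suppose that the interval in Theorem~\ref{thm:B}\textup{(i)} is not empty. Let $\bar x$ be the marking at one of its endpoints, and cut $[0,n]$ at the indices with $|\bar x_j|=1$. Then $\kappa$ belongs to an AF instanton if and only if every piece of length at least two, with the marking $\pm\bar x$, belongs to an ALF or AF instanton.
\end{corollary}
\begin{proof}
Inside each piece $|\bar x_j|<1$. By Theorem~\ref{thm:A} it suffices to show that all blocks are stable if those contained in the pieces are. We use induction on the length. Let $[a,b]$ contain a cut index $j$ in its interior. If $b-a=2$, Lemma~\ref{lem:triangle}(i) applies. Otherwise we use
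\[
\det(v_a,v_b)\,\bar x_j=\det(v_j,v_b)\,\bar x_a+\det(v_a,v_j)\,\bar x_b .
\]
It gives $D_{ab}\le D_{aj}+D_{jb}$, and Lemma~\ref{lem:triangle}(ii) or (iii) applies.
\end{proof}

\subsection{The smallest cases}
A block of size one has $\mu=2/|\kappa_j|$. A block of size at most three with entries in $\{0,\pm1\}$ has an absolute determinant at most $3$. When this is $2$ or $3$, deleting the first entry lowers it by one. By Lemma~\ref{lem:triangle} all these blocks are stable.

For $n\le4$ only the conditions $|\kappa_j|\le1$ and $|x_j|<1$ remain. Up to the sign of $\kappa$, their solutions are as follows.
\begin{itemize}[leftmargin=*]
\item $\kappa=(0)$ with $|x_1|<1$: Kerr.
\item $\kappa=(1)$ with $x_1=0$: Taub--bolt.
\item $\kappa=(1,1)$ with $0<x_1<1$: Chen--Teo.
\item $\kappa=(1,0,-1)$ with $0<x_1<1$: the manifold $X_3$ of Li and Sun.
\item $\kappa=(1,-1,1)$ with $x_1=\frac13$: the ALF instanton of \cite{ADN1,Jones}.
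\end{itemize}
This agrees with \cite{ADN2}.

For $n=5$ stability becomes a further condition. The chain $\kappa=(1,-1,1,-1)$ has $|\det Q_\kappa|=5$. Its two markings have $x_1=\frac25$ and $x_1=\frac45$, and both satisfy $|x_j|<1$ for $0<j<5$. Take the majorant $Z=(Q_\kappa^2)^{1/2}$. It is the direct sum of two $2\times2$ matrices of determinant $\sqrt5$, on the odd and on the even indices, and
\[
Z_{11}=Z_{44}=\frac{2+\sqrt5}{\sqrt{5+2\sqrt5}}<1.38,\qquad Z_{22}=Z_{33}=\frac{3+\sqrt5}{\sqrt{5+2\sqrt5}}<1.71 .
\]
The numerators in \eqref{eq:muintro} are $1+\sqrt5\,Z_{33}$ and $Z_{11}(1+Z_{33})$, each occurring twice, and both are less than $5$. So $\mu(Q_\kappa)<1$. By Theorem~\ref{thm:A}, no simply connected toric gravitational instanton, with any type of end, contains four consecutive invariant spheres with these self-intersection numbers.

\begin{thebibliography}{99}
\bibitem{Aks} S.~Aksteiner, \emph{Pure spinor factorization of Belinski--Zakharov solitons and regular gravitational instantons}, arXiv:2611.03750.
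\bibitem{ADN1} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{On the Geroch conjecture for toric gravitational instantons}, arXiv:2610.41875.
\bibitem{ADN2} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{Toric gravitational instantons with four fixed points}, arXiv:2611.05333.
\bibitem{ADN3} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{On the toric Bando--Kasue--Nakajima conjecture}, arXiv:2611.21430.
\bibitem{BKN} S.~Bando, A.~Kasue and H.~Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.
\bibitem{BZ} V.~A. Belinski and V.~E. Zakharov, \emph{Integration of the Einstein equations by means of the inverse scattering problem technique and construction of exact soliton solutions}, Sov. Phys. JETP \textbf{48} (1978), 985--994.
\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.
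\bibitem{CN} J.~Cheeger and A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015), 1093--1165.
\bibitem{CT} Y.~Chen and E.~Teo, \emph{A new AF gravitational instanton}, Phys. Lett. B \textbf{703} (2011), 359--362.
\bibitem{DMT} M.~Dunajski, L.~Mason and P.~Tod, \emph{The twistor construction of toric gravitational instantons}, arXiv:2610.41867.
\bibitem{Jones} A.~Jones, \emph{A new toric ALF gravitational instanton}, arXiv:2611.03221.
\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.
\bibitem{KL1} H.~K. Kunduri and J.~Lucietti, \emph{Existence and uniqueness of asymptotically flat toric gravitational instantons}, Lett. Math. Phys. \textbf{111} (2021), 133.
\bibitem{KL2} H.~K. Kunduri and J.~Lucietti, \emph{On the existence of toric ALE and ALF gravitational instantons}, arXiv:2604.15159.
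\bibitem{LS1} M.~Li and S.~Sun, \emph{Gravitational instantons and harmonic maps}, arXiv:2507.15284.
\bibitem{LS2} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.
\bibitem{LZ} M.~Li and R.~Zhang, \emph{On the structure and asymptotic geometry of gravitational instantons, I}, arXiv:2612.10407.
\bibitem{OR} P.~Orlik and F.~Raymond, \emph{Actions of the torus on 4-manifolds. I}, Trans. Amer. Math. Soc. \textbf{152} (1970), 531--559.
\bibitem{Oz} T.~Ozuch, \emph{Energy and topology of Ricci-flat 4-manifolds}, arXiv:2611.33132.
\bibitem{Szego} G.~Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., Amer. Math. Soc., 1975.
\bibitem{Tarski} A.~Tarski, \emph{A decision method for elementary algebra and geometry}, 2nd ed., University of California Press, 1951.
\end{thebibliography}
\end{document}
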